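\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Jac}{J^{\mathrm{cusp}}_{k+1,N}}

\title[The Gross--Kohnen--Zagier theorem for Heegner cycles]{The Gross--Kohnen--Zagier theorem for Abel--Jacobi images of Heegner cycles}
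\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Abel--Jacobi images of the Heegner cycles of weight $2k\geq 4$ and level $\Gamma_0(N)$ are the Fourier coefficients of a Jacobi cusp form of weight $k+1$ and index $N$. This holds for the complex Abel--Jacobi map and for the $p$-adic one at every prime $p$, with no condition on the level or on the discriminants. Such a statement was predicted by Gross, Kohnen and Zagier. As an application, the Heegner classes attached to a newform $f$ lie on one line over the Hecke field of $f$, and their positions on this line are the coefficients of the Jacobi form corresponding to $f$.
\end{abstract}

\maketitle
\footnote{2020 Mathematics Subject Classification 11G18, 11F50, 14C25. Keywords: Heegner cycles, Abel--Jacobi maps, Jacobi forms.}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

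\subsection{The Gross--Kohnen--Zagier theorem for Heegner cycles}
Let $N\geq 1$ be an integer. A negative integer $D$ and a class $r\in\Z/2N\Z$ with $D\equiv r^2 \bmod 4N$ determine a Heegner divisor on $X_0(N)$, and hence a rational point of its Jacobian. Gross, Kohnen and Zagier \cite{GKZ87} proved that the components of these points at a newform of weight two lie on a line, and that their positions are given by a Jacobi form of weight two and index $N$. Borcherds \cite{Bo99} later proved the modularity of the whole generating series by constructing rational functions with Heegner divisors.

In weight $2k\geq 4$, Heegner divisors are replaced by Heegner cycles. These are homologically trivial cycles of codimension $k$ on a Kuga--Sato variety of dimension $2k-1$. The analytic identities of \cite{GKZ87} hold in every even weight, and they lead to the prediction (Chapter V of \cite{GKZ87}) that Heegner cycles are governed in the same way by Jacobi forms of weight $k+1$. Neither proof in weight two carries over. The first needs the non-degeneracy of the height pairing, which is unknown in higher codimension. The second would need higher Chow cycles in place of Borcherds products.

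The arithmetic applications of Heegner cycles use their Abel--Jacobi images, and we prove the prediction for these images. Let $w$ be a place of $\Q$. Let $V_w$ be the parabolic cohomology of weight $2k$ and level $\Gamma_0(N)$, twisted by $k$. It is a $p$-adic representation of $\mathrm{Gal}(\overline{\Q}/\Q)$ if $w=p$, and a rational Hodge structure of weight $-1$ if $w=\infty$. The target of the Abel--Jacobi map is
$$\cJ_p:=H^1(\Q,V_p),\qquad \cJ_\infty:=V_{\infty,\C}/(F^0V_{\infty,\C}+V_\infty).$$
We denote by $y_w(D,r)\in\cJ_w$ the class of the $\Q$-rational Heegner cycle attached to $(D,r)$; see Definition \ref{heegner} and Remark \ref{classical}. Let $\Jac$ be the space of Jacobi cusp forms of weight $k+1$ and index $N$, and let $\Jac(\Q)$ consist of those with rational Fourier coefficients. Our main theorem is as follows (Theorem \ref{precise} is a more precise version).

\begin{thm}\label{main}
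For every $N\geq 1$, every $k\geq 2$ and every place $w$ of $\Q$, one has
$$\sum_{\substack{n,r\in\Z\\ r^2<4Nn}}y_w(r^2-4Nn,r)\,q^n\zeta^r\ \in\ \Jac(\Q)\otimes_{\Q}\cJ_w .$$
\end{thm}

\begin{rem}
The tensor product is over $\Q$. Thus the Heegner classes span a $\Q$-vector space of dimension at most $\dim\Jac$, even though a non-zero $\cJ_w$ has infinite dimension over $\Q$. The prime $p$ may divide $2N$, and $D$ need not be fundamental or prime to $Np$.
\end{rem}

We do not prove the corresponding statement in the Chow group. By Theorem \ref{precise}, it would follow from the injectivity of any one of the Abel--Jacobi maps on the span of the Heegner cycles, which is part of the Beilinson--Bloch conjectures.

Earlier work on this problem goes mainly through heights and Green functions. Building on Zhang's height formula \cite{Zh97}, Xue \cite{Xu10} obtained a theorem of Gross--Kohnen--Zagier type assuming the non-degeneracy of the height pairing. Further results in terms of this pairing are due to Bruinier--Ehlen--Yang \cite{BEY21} and Qiu \cite{Qi21}. Zemel \cite{Ze15} proved modularity modulo relations coming from singular theta lifts, which are not known to be rational equivalences. For $w=\infty$, Hopkins \cite{Ho10} conjectured a statement of this kind and tested it numerically, and the results of \cite{ABS22} on periods of meromorphic modular forms are closely related. For $w=p$, Nekov\'a\v{r}'s Euler system argument \cite{Ne92} shows, under some hypotheses, that the Selmer group of a newform has dimension one once a Heegner class is non-zero. It does not give the ratio of two Heegner classes, or show that this ratio is algebraic. Longo and Nicole \cite{LN19} studied the question in Hida families. We know of no published unconditional proof of Theorem \ref{main}.

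We now state the application to newforms. Let $f\in S_{2k}(\Gamma_0(N))$ be a normalized newform with Hecke field $\Q(f)$ and root number $\varepsilon(f)$. The $f$-component $\cJ_{w,f}$ of $\cJ_w$ is a $\Q(f)$-vector space, and we denote by $y_{w,f}(D,r)$ the projection of $y_w(D,r)$ to it. If $\varepsilon(f)=-1$, then Skoruppa and Zagier \cite{SZ88} attach to $f$ a non-zero form
$$\phi_f=\sum_{n,r}c_f(r^2-4Nn,r)\,q^n\zeta^r\in\Jac ,$$
unique up to a scalar. We scale it so that one of its coefficients is $1$.

\begin{thm}\label{newform}
Let $k\geq 2$, and let $w$ be any place of $\Q$.
\begin{itemize}
\item[(1)] If $\varepsilon(f)=+1$, then $y_{w,f}(D,r)=0$ for all $(D,r)$.
\item[(2)] If $\varepsilon(f)=-1$, then $c_f(D,r)\in\Q(f)$, and there is $y_{w,f}\in\cJ_{w,f}$ such that
$$y_{w,f}(D,r)=c_f(D,r)\cdot y_{w,f}\qquad\text{for all }(D,r).$$
\item[(3)] Assume that $\varepsilon(f)=-1$, and that $D\equiv r^2\bmod 4N$ is a negative fundamental discriminant prime to $N$. Then $y_{w,f}(D,r)\neq 0$ if and only if $y_{w,f}\neq0$ and $L(f,\chi_D,k)\neq 0$.
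\end{itemize}
\end{thm}

In particular, the vanishing of $L(f,\chi_D,k)$ forces the Heegner class to vanish in every realization. One expects that $y_{w,f}\neq 0$ exactly when $L'(f,k)\neq 0$; this is not proved here.

For example, take $N=1$ and $2k=18$. Then $\Jac$ is spanned by the form $\phi_{10,1}$ of \cite{EZ85}. For every $w$, the classes of discriminant $-4$, $-7$, $-8$ are therefore $-2$, $-16$, $36$ times the class of discriminant $-3$.

\subsection{Outline of the proof of the main theorem}
Map $Y_0(N)$ to the product of two modular curves of level one, by sending a cyclic isogeny $\pi:E\to E'$ to $(E,E')$. The $n$-th Hecke correspondence meets this curve where there is a second isogeny $\varphi:E\to E'$ of degree $n$. Apart from the multiples of $\pi$, this happens exactly at the Heegner points of discriminant $r^2-4Nn$, where $r=\tr(\pi^\vee\varphi)$.

For each $m\geq 1$, the Hecke correspondence carries the section $\Sym^m\varphi$ of a local system on the product. This gives a class $t_m(n)$ in degree two absolute cohomology. The geometric cohomology of this local system is concentrated in degree two. Hence $t_m(n)$ is determined by its geometric class, which is the Hecke operator $T_n$ in weight $m+2$. It follows that $\sum_n t_m(n)q^n$ is a cusp form of weight $m+2$ and level one.

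We then pull $t_m(n)$ back to $Y_0(N)$ and project its coefficients to $\Sym^{2k-2}$. For $m=k-1+\nu$, the result is
$$\sum_{r^2<4Nn}P_\nu(r,n)\,y_w(r^2-4Nn,r),$$
where $P_\nu$ is the Gegenbauer polynomial defined in \eqref{gegenbauer}. The same polynomials appear in the Taylor expansion of a Jacobi form of weight $k+1$. Letting $m$ vary, we find that all the modified Taylor coefficients of our generating series are modular forms, and this characterizes Jacobi forms.

The idea of obtaining relations among Heegner points from a surface with no first cohomology is due to Zagier \cite{Za85}. It was developed for other Shimura varieties by Yuan--Zhang--Zhang \cite{YZZ09} and Kudla \cite{Ku21}. Pull-backs of Hecke correspondences also give the Chow--Heegner points of Darmon--Rotger--Sols \cite{DRS12}, and the theory of Taylor coefficients is that of Eichler--Zagier \cite{EZ85}. What we add is the use of all the coefficient systems $\Sym^m$ at once, on a single surface.

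\subsection{Contents of the article}
The Heegner classes are defined in \S2, after the necessary facts on absolute cohomology. In \S3, we prove the modularity of the classes $t_m(n)$ and compute their pull-backs. The main theorem is deduced in \S4, and Theorem \ref{newform} in \S5. The appendix contains the criterion for a formal series to be a Jacobi form.

\subsection*{Notation}
We fix $N\geq1$, $k\geq 2$ and a place $w$, which is usually omitted from the notation. We put $j:=k-1\geq 1$. The polynomials $P_\nu(r,n)$ are defined by
\begin{equation}\label{gegenbauer}
\sum_{\nu\geq0}P_\nu(r,n)X^\nu=(1-rX+NnX^2)^{-k}.
\end{equation}
We put $q=e^{2\pi i\tau}$ and $\zeta=e^{2\pi iz}$. The dual of an isogeny $\varphi$ is $\varphi^\vee$, and $\chi_D$ is the quadratic character of discriminant $D$. A series with coefficients in a $\Q$-vector space $H$ is said to belong to $\Jac(\Q)\otimes_\Q H$ if it is a finite sum $\sum_i\phi_ih_i$ with $\phi_i\in\Jac(\Q)$ and $h_i\in H$.

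\section{Heegner classes on modular curves}

\subsection{Absolute cohomology and Gysin maps}
Let $X$ be a smooth variety over $\Q$.

If $w=p$, a \emph{local system} on $X$ is a lisse $\Q_p$-sheaf. We work in the constructible derived category of $\Q_p$-sheaves \cite{BS15}, and we put $\overline X:=X_{\overline\Q}$.

If $w=\infty$, a local system is a polarizable variation of rational Hodge structure on $X_\C$. We work in the derived category of mixed Hodge modules \cite{Sa90}, and we put $\overline X:=X(\C)$.

In both cases we have the six operations, proper base change, the projection formula and purity. Let $\one$ be the unit object. For a local system $\cW$, put
$$H^i(X,\cW):=\Hom(\one,\cW[i]).$$
This is continuous \'etale cohomology \cite{Ja88} if $w=p$, and absolute Hodge cohomology if $w=\infty$. The geometric cohomology $H^b(\overline X,\cW)$ is a Galois representation or a mixed Hodge structure, and there is a Leray spectral sequence
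$$\Ext^a(\one,H^b(\overline X,\cW))\Longrightarrow H^{a+b}(X,\cW).$$
Here $\Ext^a(\one,-)$ means continuous Galois cohomology, respectively extensions of graded polarizable mixed Hodge structures. If $H^b(\overline X,\cW)=0$ for all $b\neq b_0$, we get
\begin{equation}\label{leray}
H^i(X,\cW)=\Ext^{i-b_0}(\one,H^{b_0}(\overline X,\cW)).
\end{equation}
The same holds for cohomology with compact support.

Let $h:Z\to X$ be a finite unramified morphism of smooth varieties with $\dim Z=\dim X-1$. Purity gives the Gysin map $\gamma_h:h_*\one\to\one(1)[2]$. A section $s\in H^0(Z,h^*\cW)$ is the same as a morphism $\one\to h_*h^*\cW=h_*\one\otimes\cW$. We define
$$\cl(Z,s):=(\gamma_h\otimes\mathrm{id}_{\cW})\circ s\ \in H^2(X,\cW(1)).$$
This class is functorial in $\cW$. It is compatible with pull-back and trace along finite \'etale maps.

\begin{lemma}\label{pullback}
In this situation, assume that $X$ is a surface. Let $\iota:C\to X$ be a morphism from a smooth curve, and let $\rho:\iota^*\cW\to\cV$ be a morphism of local systems on $C$. Assume that $Z\times_XC$ is a disjoint union $W_0\sqcup W_1$ of open and closed subschemes such that
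\begin{itemize}
\item[(a)] $W_0$ is finite over $\Q$ and reduced,
\item[(b)] $\rho(s|_{W_1})=0$.
\end{itemize}
Then $\rho(\iota^*\cl(Z,s))=\cl(W_0,\rho(s|_{W_0}))$ in $H^2(C,\cV(1))$.
\end{lemma}

\begin{proof}
Let $h_i:W_i\to C$ be the projections. Since $h$ is finite, we have $\iota^*h_*\one=h_{0*}\one\oplus h_{1*}\one$. Write $\iota^*\gamma_h=\gamma_0+\gamma_1$ accordingly. Then
$$\rho(\iota^*\cl(Z,s))=\sum_{i=0,1}(\gamma_i\otimes\mathrm{id}_{\cV})\circ\rho(s|_{W_i}).$$
The term $i=1$ vanishes by (b). By purity, $\Hom(h_{0*}\one,\one(1)[2])=H^0(W_0,\one)$, and $\gamma_{h_0}$ corresponds to the constant function $1$. The value of $\gamma_0$ at a geometric point of $W_0$ is the local intersection number of $C$ with the corresponding branch of $Z$. This number is $1$ by (a). Hence $\gamma_0=\gamma_{h_0}$.
\end{proof}

\subsection{Curves of isogenies}
To avoid stacks we use an auxiliary level structure. Let $Y$ be the smooth affine curve over $\Q$ classifying elliptic curves $E$ with an isomorphism $\lambda:(\Z/3\Z)^2\to E[3]$. The group $G:=\mathrm{GL}_2(\Z/3\Z)$ acts on $Y$ and on the universal elliptic curve. Put $S:=Y\times Y$.

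For $n\geq1$, let $Z_n$ be the scheme classifying $(E,\lambda,E',\lambda',\varphi)$, where $\varphi:E\to E'$ is an isogeny of degree $n$. No compatibility between $\varphi$, $\lambda$ and $\lambda'$ is imposed. The map $Z_n\to S$ is finite and unramified. Both projections $p_1,p_2:Z_n\to Y$ are finite \'etale, because we are in characteristic zero. In particular, $Z_n$ is a smooth curve.

Let $C\subset Z_N$ be the open and closed subscheme where the isogeny has cyclic kernel. We denote the universal isogeny over $C$ by $\pi:E\to E'$, and the natural map by $\iota:C\to S$. The group $G\times G$ acts on $C$, and the quotient stack is the modular stack of level $\Gamma_0(N)$.

A point of $Z_n\times_SC$ is a point of $C$ together with an isogeny $\varphi:E\to E'$ of degree $n$. Put
$$x:=\pi^\vee\varphi\in\End(E),\qquad r:=\tr(x),\qquad \delta:=2x-r .$$
Then $\deg x=Nn$ and $\delta^2=r^2-4Nn\leq 0$. The integer $r$ is locally constant, so we have a decomposition
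\begin{equation}\label{decomp}
Z_n\times_SC=\bigsqcup_{r^2\leq 4Nn}W(n,r)
\end{equation}
into open and closed subschemes.

\begin{lemma}\label{transversal}
If $r^2=4Nn$, then $\delta=0$ on $W(n,r)$. If $r^2<4Nn$, then $W(n,r)$ is finite over $\Q$ and reduced.
\end{lemma}

\begin{proof}
The first statement holds because $\End(E)$ has no non-zero nilpotent elements. For the second, take a complex point of $W(n,r)$ and lift its image in $S(\C)$ to a pair $(\tau_0,\tau_0')$ of points of the upper half plane. The branches of $Z_n$ and $C$ through this point are the graphs $\tau'=g_1\tau$ and $\tau'=g_2\tau$, where $g_1,g_2\in\mathrm{GL}_2^+(\Q)$ are given by the actions of $\varphi$ and $\pi$ on homology. The element $g_2^{-1}g_1$ fixes $\tau_0$. It is not a scalar, because $x\notin\Q$. It is therefore a non-trivial rotation about $\tau_0$, and its derivative at $\tau_0$ is not $1$. Hence the two graphs meet transversally.
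\end{proof}

Let $c$ be a geometric point of $C$. For a negative rational number $D$ and $r\in\Z$, put
\begin{equation}\label{Lc}
L_c(D,r):=\left\{\delta\in\End(E)\otimes\Q\ \middle|\ \delta^2=D,\ \tfrac{r+\delta}{2}\in\pi^\vee\Hom(E,E')\right\}.
\end{equation}
Since $\pi^\vee\pi=N$, this set depends on $r$ only modulo $2N$. The element $(r+\delta)/2$ has trace $r$ and degree $(r^2-D)/4$. So $L_c(D,r)$ is empty unless $D=r^2-4Nn$ for an integer $n$, and in that case it is the fiber of $W(n,r)$ over $c$.

\subsection{Definition of the Heegner classes}
Let $\cH$ be the local system on $Y$ given by the first rational homology of the universal elliptic curve (the rational Tate module if $w=p$). It carries the alternating pairing $\langle\,,\rangle:\cH\times\cH\to\one(1)$. On any scheme over $S$, we write $\cH$ and $\cH'$ for its pull-backs by the two projections. On $C$, put
$$\cV:=\Sym^{2j}(\cH^\vee)(j).$$
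We view the sections of $\cV$ as homogeneous polynomial functions of degree $2j$ on $\cH$ with values in $\one(j)$. An element $\delta\in\End(E)\otimes\Q$ gives such a function, namely
$$[\delta]:u\longmapsto\langle u,\delta u\rangle^j .$$
In particular, we have a section $[\delta]\in H^0(W(n,r),\cV)$.

\begin{defn}\label{heegner}
For $D=r^2-4Nn<0$, we put
$$y(D,r):=\cl(W(n,r),[\delta])\in H^2(C,\cV(1)).$$
For the other negative rational numbers $D$, we put $y(D,r):=0$.
\end{defn}

Thus $y(D,r)$ is the class of the zero-cycle with coefficients in $\cV$ whose value at a geometric point $c$ is $\sum_{\delta\in L_c(D,r)}[\delta]$. It depends only on $D$ and on $r \bmod 2N$, and it is invariant under $G\times G$.

We explain why it lies in $\cJ_w$. Let $H^1_{\mathrm{par}}$ be the image of $H^1_c(\overline C,\cV(1))$ in $H^1(\overline C,\cV(1))$. Then
$$V_w=(H^1_{\mathrm{par}})^{G\times G},\qquad \cJ_w=\Ext^1(\one,V_w).$$
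On each component of $\overline C$, the monodromy group of $\cH$ is Zariski dense in $\SL_2$. As $j\geq1$ and $C$ is affine, both $H^b(\overline C,\cV)$ and $H^b_c(\overline C,\cV)$ vanish for $b\neq1$. By \eqref{leray}, the map which forgets supports factors as
$$H^2_c(C,\cV(1))\longrightarrow\Ext^1(\one,H^1_{\mathrm{par}})\longrightarrow\Ext^1(\one,H^1(\overline C,\cV(1)))=H^2(C,\cV(1)).$$
The quotient $H^1(\overline C,\cV(1))/H^1_{\mathrm{par}}$ comes from the cusps. Over their field of definition it is a sum of copies of $\one(-j)$. It has no invariants, so the second arrow is injective. The class $y(D,r)$ has compact support, so it belongs to the subspace $\cJ_w$ of $H^2(C,\cV(1))$.

\begin{rem}\label{classical}
We compare this with the usual description. Take $E=\C/(\Z\tau+\Z)$ and $E'=\C/(\Z\tau+\frac1N\Z)$. An endomorphism $x$, with $x\tau=a\tau+b$ and $x=e\tau+d$, lies in $\pi^\vee\Hom(E,E')$ if and only if $N\mid a$ and $N\mid e$. Then $\tau$ is a root of the quadratic form $[e,d-a,-b]$. This identifies $L_c(D,r)$ with the set of integral forms of discriminant $D$ which vanish at $\tau$, have first coefficient divisible by $N$, and have middle coefficient congruent to $r$ modulo $2N$. Both positive and negative definite forms occur. Hence $W(n,r)$ is the pull-back to $C$ of the sum of the Heegner divisors of \cite{GKZ87} attached to $(D,r)$ and $(D,-r)$.

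The Heegner cycle in the fiber $E^{2j}$ of the Kuga--Sato variety is obtained by applying Scholl's projector \cite{Sc90} to the $j$-th power of the divisor
$$\mathrm{Graph}(\delta)-E\times\{0\}-|D|\cdot\{0\}\times E .$$
Its cohomology class in this fiber is $[\delta]$, up to a non-zero rational factor depending only on $k$. The projector cuts out $H^2(C,\cV(1))$ from the absolute cohomology of the open Kuga--Sato variety, and cycle classes commute with push-forward from a fiber. So, up to this factor, $y(D,r)$ is the Abel--Jacobi image of the $\Q$-rational Heegner cycle (see \cite{Ne95}, Chapter II, for $w=p$). The factor plays no role in our statements.
\end{rem}

\section{Hecke correspondences with coefficients}

\subsection{Modularity of the classes of Hecke correspondences}
For $m\geq1$, consider the local system
$$\cW_m:=\mathcal{H}om(\Sym^m\cH,\Sym^m\cH')$$
on $S$. The universal isogeny over $Z_n$ gives a section $\Sym^m\varphi\in H^0(Z_n,\cW_m)$. We put
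$$t_m(n):=\cl(Z_n,\Sym^m\varphi)\in H^2(S,\cW_m(1)).$$

\begin{prop}\label{modular}
Let $m\geq1$. For every $\Q$-linear map $\alpha:H^2(S,\cW_m(1))\to\Q$, the series $\sum_{n\geq1}\alpha(t_m(n))q^n$ belongs to $S_{m+2}(\SL_2(\Z))$.
\end{prop}

\begin{proof}
Let $\cL:=(\Sym^m\cH)^\vee$ on $Y$, so that $\cW_m=\cL\boxtimes\cL^\vee$. Since $m\geq1$ and $Y$ is affine, the geometric cohomology of $\cL$ and of $\cL^\vee$ is concentrated in degree one. By the K\"unneth formula, that of $\cW_m$ is concentrated in degree two. Hence \eqref{leray} shows that the map
\begin{equation}\label{inject}
H^2(S,\cW_m(1))\longrightarrow H^2(\overline S,\cW_m(1))
\end{equation}
is injective. By Poincar\'e duality, its target is
$$H^1(\overline Y,\cL)\otimes H^1(\overline Y,\cL^\vee(1))=\Hom\bigl(H^1_c(\overline Y,\cL),H^1(\overline Y,\cL)\bigr).$$
The class of a correspondence is sent to the map which it induces. So, up to a sign independent of $n$, the image of $t_m(n)$ is the composite
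$$H^1_c(\overline Y,\cL)\xrightarrow{\ \mathrm{can}\ }H^1(\overline Y,\cL)\xrightarrow{\ p_{1*}\varphi^*p_2^*\ }H^1(\overline Y,\cL).$$

The fiber of $p_1$ over $(E,\lambda)$ consists of the pairs $(K,\lambda')$, where $K\subset E$ is a subgroup of order $n$ and $\lambda'$ is any level structure on $E/K$. Therefore
$$p_{1*}\varphi^*p_2^*=T_n\circ\sum_{g\in G}g,$$
where $T_n$ is the usual Hecke operator on the level one cohomology $H^1(\overline Y,\cL)^G$. The image of $(\sum_{g}g)\circ\mathrm{can}$ is the parabolic cohomology of $\SL_2(\Z)$. By the Eichler--Shimura isomorphism \cite{De71}, the complexification of its Betti form is the sum of $S_{m+2}(\SL_2(\Z))$ and its complex conjugate, compatibly with all the $T_n$. (For odd $m$, all these spaces are zero.)

Now let $\mathbb T$ be the $\Q$-span of the $T_n$ in $\End(S_{m+2}(\SL_2(\Z)))$. Suppose that a finite sum $\sum a_nT_n$ with $a_n\in\Q$ is zero in $\mathbb T$. It then kills the parabolic cohomology, so $\sum a_nt_m(n)=0$ by the injectivity of \eqref{inject}. Hence $T_n\mapsto\alpha(t_m(n))$ is a well-defined linear form on $\mathbb T$. By the duality between the Hecke algebra and cusp forms, every linear form $\beta$ on $\mathbb T$ gives a cusp form $\sum\beta(T_n)q^n$. This proves the proposition.
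\end{proof}

\subsection{Pull-back to the modular curve}
Let $m\geq j$. We define a morphism of local systems
$$\rho_m:\iota^*\cW_m\longrightarrow\cV$$
on $C$. Work in a fiber, and choose a basis of $\one(1)$. For $u\in\cH$, let $e_u\in\End(\cH)$ be the map $v\mapsto\langle u,v\rangle u$. For $A\in\Hom(\Sym^m\cH,\Sym^m\cH')$, define $\rho_m(A)(u)$ to be the coefficient of $s^j$ in the polynomial
$$\tr\bigl(\Sym^m(\pi^\vee)\circ A\circ\Sym^m(1+2s\,e_u)\bigr).$$
This coefficient is linear in $A$ and homogeneous of degree $j$ in $e_u$. It is therefore a polynomial of degree $2j$ in $u$ which, viewed with values in $\one(j)$, does not depend on the basis of $\one(1)$. The map $\rho_m$ is built from $\pi^\vee$ and $\langle\,,\rangle$ by tensor operations, so it is a morphism of local systems.

\begin{lemma}\label{clebsch}
On $W(n,r)$, one has $\rho_m(\Sym^m\varphi)=P_{m-j}(r,n)\,[\delta]$.
\end{lemma}

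\begin{proof}
The endomorphism $x=\pi^\vee\varphi$ of $\cH$ has trace $r$ and determinant $Nn$. The map $e_u$ is nilpotent, and $\tr(xe_u)=\langle u,xu\rangle=\frac12\langle u,\delta u\rangle$. So $x(1+2se_u)$ has trace $r+s\langle u,\delta u\rangle$ and determinant $Nn$. It follows that
$$\sum_{m\geq0}\tr\bigl(\Sym^m(x(1+2se_u))\bigr)X^m=\frac{1}{1-(r+s\langle u,\delta u\rangle)X+NnX^2}.$$
The coefficient of $s^j$ on the right is
$$\langle u,\delta u\rangle^jX^j(1-rX+NnX^2)^{-j-1}.$$
Since $j+1=k$, the lemma follows from \eqref{gegenbauer} on comparing the coefficients of $X^m$.
\end{proof}

\begin{prop}\label{trace}
For all $\nu\geq0$ and $n\geq1$, one has
$$\rho_{j+\nu}\bigl(\iota^*t_{j+\nu}(n)\bigr)=\sum_{r^2<4Nn}P_\nu(r,n)\,y(r^2-4Nn,r)$$
in $H^2(C,\cV(1))$.
\end{prop}

\begin{proof}
In \eqref{decomp}, let $W_0$ be the union of the terms with $r^2<4Nn$, and let $W_1$ be the union of those with $r^2=4Nn$. By Lemma \ref{transversal}, $W_0$ is finite and reduced, and $\delta=0$ on $W_1$. Since $j\geq1$, we have $[\delta]=0$ on $W_1$. By Lemma \ref{clebsch}, $\rho_{j+\nu}(\Sym^{j+\nu}\varphi)$ vanishes on $W_1$. So Lemma \ref{pullback} applies, and Lemma \ref{clebsch} evaluates the contribution of $W_0$.
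\end{proof}

\section{The generating series of Heegner classes}

\subsection{Statement of the main theorem}
The space $\Jac$ is finite dimensional (\cite{EZ85}, Theorem 1.1), and hence so is the $\Q$-vector space $\Jac(\Q)$. The coefficient of $q^n\zeta^r$ in a Jacobi form of index $N$ depends only on $r^2-4Nn$ and $r\bmod 2N$. We can therefore choose pairs $(D_1,r_1),\dots,(D_d,r_d)$ and a basis
$$\phi_i=\sum_{n,r}c_i(r^2-4Nn,r)\,q^n\zeta^r\qquad(1\leq i\leq d)$$
of $\Jac(\Q)$ such that $(c_i(D_l,r_l))_{i,l}$ is the identity matrix. These choices do not involve $w$.

\begin{thm}\label{precise}
For every place $w$ and every pair $(D,r)$ with $D<0$ and $D\equiv r^2\bmod 4N$, one has
$$y_w(D,r)=\sum_{i=1}^dc_i(D,r)\,y_w(D_i,r_i).$$
\end{thm}

This says that the generating series equals $\sum_i\phi_i\cdot y_w(D_i,r_i)$, so it implies Theorem \ref{main}.

\subsection{Proof of the main theorem}
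\begin{proof}[Proof of Theorem \ref{precise}]
Let $\alpha:H^2(C,\cV(1))\to\Q$ be any $\Q$-linear map, and put $c(D,r):=\alpha(y(D,r))$. By Proposition \ref{trace}, for every $\nu\geq0$ we have
$$\sum_{n\geq1}\Bigl(\sum_{r^2<4Nn}P_\nu(r,n)\,c(r^2-4Nn,r)\Bigr)q^n=\sum_{n\geq1}(\alpha\circ\rho_{j+\nu}\circ\iota^*)(t_{j+\nu}(n))\,q^n .$$
By Proposition \ref{modular}, this is a cusp form of level one and weight $j+\nu+2=k+1+\nu$. Proposition \ref{criterion} of the appendix now shows that
$$\Phi:=\sum_{r^2<4Nn}c(r^2-4Nn,r)\,q^n\zeta^r$$
belongs to $\Jac(\Q)$. By the choice of the basis, $\Phi=\sum_ic(D_i,r_i)\phi_i$. In other words, $\alpha$ kills
$$y(D,r)-\sum_{i=1}^dc_i(D,r)\,y(D_i,r_i).$$
Since $\alpha$ is arbitrary, this element is zero.
\end{proof}

\section{An application to newforms}

\subsection{Recall of the results of Skoruppa--Zagier and Gross--Kohnen--Zagier}
Let $\ell\nmid 2N$ be a prime. The Hecke operator $T_\ell$ on $\Jac$ sends a form with coefficients $c(D,r)$ to the form with coefficients
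\begin{equation}\label{jacobihecke}
c(\ell^2D,\ell r)+\Bigl(\frac D\ell\Bigr)\ell^{k-1}c(D,r)+\ell^{2k-1}c(D/\ell^2,r/\ell).
\end{equation}
Here $r/\ell$ is computed modulo $2N$, and the last term is zero if $\ell^2\nmid D$ (see \cite{EZ85}, \S4). We need the following two facts, for a normalized newform $f=\sum a_nq^n\in S_{2k}(\Gamma_0(N))$.

\begin{thm}\label{known}
\begin{itemize}
\item[]
\item[(1)] \textup{(\cite{SZ88}, Theorem 5)} The subspace of $\Jac$ on which $T_\ell=a_\ell$ for all $\ell\nmid 2N$ is zero if $\varepsilon(f)=+1$. It is a line $\C\phi_f$ if $\varepsilon(f)=-1$.
\item[(2)] \textup{(\cite{GKZ87}, Chapter II, \S4, Corollary 1)} Assume that $\varepsilon(f)=-1$. If $D\equiv r^2\bmod 4N$ is a negative fundamental discriminant prime to $N$, then $|c_f(D,r)|^2$ is a positive multiple of $L(f,\chi_D,k)$.
\end{itemize}
\end{thm}

\subsection{Hecke operators on Heegner classes}
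Let $c$ be a geometric point of $C$. Each of the $\ell+1$ subgroups of order $\ell$ of $E$ gives an isogeny $\psi:E\to E_\psi$. The subgroup $\psi(\ker\pi)$ then gives a point $c_\psi$ of $C$, well defined up to the choice of level structures. The operator $T_\ell$ on $V_w$, and hence on $\cJ_w$, is induced by this finite \'etale correspondence. It sends the class of a $G\times G$-invariant zero-cycle $\mathfrak z$ with coefficients in $\cV$ to the class of the zero-cycle
$$c\longmapsto\sum_\psi\psi^*\mathfrak z(c_\psi),\qquad\text{where }(\psi^*F)(u)=F(\psi u).$$

\begin{prop}\label{hecke}
For $D=r^2-4Nn<0$ and every prime $\ell\nmid2N$, one has
$$T_\ell\,y(D,r)=y(\ell^2D,\ell r)+\Bigl(\frac D\ell\Bigr)\ell^{k-1}y(D,r)+\ell^{2k-1}y(D/\ell^2,r/\ell).$$
\end{prop}

\begin{proof}
We compare the underlying zero-cycles at a geometric point $c$. Let $\Lambda$ be the $\ell$-adic Tate module of $E$. Through $\psi$, the Tate modules of the curves $E_\psi$ become the $\ell+1$ lattices $\Lambda_\psi$ which contain $\Lambda$ with index $\ell$. Let $\Delta$ be the set of $\delta\in\End(E)\otimes\Q$ such that
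$$\delta^2=D\qquad\text{and}\qquad\tfrac{r+\delta}{2}\in\pi^\vee\Hom(E,E')\otimes\Z[1/\ell].$$
For $\beta\in\End(E)\otimes\Q$, put $I(\beta):=1$ if $\beta\Lambda\subset\Lambda$, and $I(\beta):=0$ otherwise.

As $\ell\nmid 2N$, the condition at $\ell$ in \eqref{Lc} says only that $\delta$ preserves the Tate module. This has two consequences. First,
\begin{equation}\label{scale}
L_c(\ell^{2i}D,\ell^ir)=\{\ell^i\delta\mid\delta\in\Delta,\ I(\ell^i\delta)=1\}\qquad(i=-1,0,1).
\end{equation}
Second, $L_{c_\psi}(D,r)$ consists of the elements $\psi\delta\psi^{-1}$ with $\delta\in\Delta$ and $\delta\Lambda_\psi\subset\Lambda_\psi$.

Since $\langle\psi u,\psi\delta u\rangle=\ell\langle u,\delta u\rangle$, we have $\psi^*[\psi\delta\psi^{-1}]=\ell^j[\delta]$. So the left hand side of the proposition has the value
$$\ell^j\sum_{\delta\in\Delta}\mu(\delta)[\delta]$$
at $c$, where $\mu(\delta)$ is the number of $\delta$-stable lattices among the $\Lambda_\psi$. We claim that
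\begin{equation}\label{count}
\mu(\delta)=I(\ell\delta)+\Bigl(\frac D\ell\Bigr)I(\delta)+\ell\,I(\delta/\ell).
\end{equation}

Suppose first that $I(\delta)=1$. Then $\mu(\delta)$ is the number of $\delta$-stable lines in $\Lambda/\ell\Lambda$. If $\delta$ is zero modulo $\ell$, this number is $\ell+1$, and $\ell\mid D$. Otherwise $\delta$ is non-scalar modulo $\ell$, with characteristic polynomial $X^2-D$, and the number is $1+(\frac D\ell)$.

Suppose next that $I(\delta)=0$. If some $\Lambda_\psi$ is stable, then $\ell\delta\Lambda\subset\ell\Lambda_\psi\subset\Lambda$. Conversely, assume that $I(\ell\delta)=1$. Then $\ell\delta$ is non-zero and nilpotent modulo $\ell$, so $\Lambda+\delta\Lambda$ contains $\Lambda$ with index $\ell$. This lattice is stable, and it is contained in every stable $\Lambda_\psi$. Hence $\mu(\delta)=1$. This proves \eqref{count}.

Finally, $[\ell^i\delta]=\ell^{ij}[\delta]$. By \eqref{scale}, the three terms of \eqref{count} contribute the values at $c$ of
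$$y(\ell^2D,\ell r),\qquad\Bigl(\frac D\ell\Bigr)\ell^jy(D,r),\qquad\ell^{2j+1}y(D/\ell^2,r/\ell).$$
As $j=k-1$, this is the stated formula.
\end{proof}

\subsection{Heegner classes of a newform}
Let $\mathbb T_N$ be the $\Q$-subalgebra of $\End(S_{2k}(\Gamma_0(N)))$ generated by the $T_\ell$ with $\ell\nmid 2N$. It is a product of number fields, one of which is $\Q(f)$. By the Eichler--Shimura isomorphism it acts on $V_w$, and hence on $\cJ_w$. The $f$-component of $\cJ_w$ is $\cJ_{w,f}:=\cJ_w\otimes_{\mathbb T_N}\Q(f)$.

\begin{proof}[Proof of Theorem \ref{newform}]
For a $\Q(f)$-linear map $\alpha:\cJ_{w,f}\to\Q(f)\subset\C$, put
$$\Phi_\alpha:=\sum_{r^2<4Nn}\alpha\bigl(y_{w,f}(r^2-4Nn,r)\bigr)\,q^n\zeta^r .$$
By Theorem \ref{precise}, $\Phi_\alpha\in\Jac$. By Proposition \ref{hecke} and \eqref{jacobihecke}, we have $T_\ell\Phi_\alpha=a_\ell\Phi_\alpha$ for all $\ell\nmid2N$.

If $\varepsilon(f)=+1$, then Theorem \ref{known} (1) gives $\Phi_\alpha=0$ for every $\alpha$. This proves (1).

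Assume that $\varepsilon(f)=-1$, and let $(D_0,r_0)$ be a pair with $c_f(D_0,r_0)=1$. The group $\mathrm{Aut}(\C)$ preserves the spaces of modular forms of level one, so by Proposition \ref{criterion} it preserves $\Jac$. By Theorem \ref{known} (1), the subgroup $\mathrm{Aut}(\C/\Q(f))$ fixes $\phi_f$. Hence $c_f(D,r)\in\Q(f)$. Put $y_{w,f}:=y_{w,f}(D_0,r_0)$. Then $\Phi_\alpha=\alpha(y_{w,f})\phi_f$, so every $\alpha$ kills $y_{w,f}(D,r)-c_f(D,r)\,y_{w,f}$. This proves (2). Part (3) follows from (2) and Theorem \ref{known} (2).
\end{proof}

\appendix

\section{Formal Jacobi series and their Taylor coefficients}

The following proposition is essentially in \S3 of \cite{EZ85}. Our series is only formal at the outset, so we also have to prove that it converges.

\begin{prop}\label{criterion}
Let $c(D,r)$ be complex numbers, indexed by negative integers $D$ and classes $r\in\Z/2N\Z$ with $D\equiv r^2\bmod 4N$. The formal series
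$$\Phi=\sum_{r^2<4Nn}c(r^2-4Nn,r)\,q^n\zeta^r$$
is the Fourier expansion of an element of $\Jac$ if and only if, for every $\nu\geq0$, the series
$$\xi_\nu:=\sum_{n\geq1}\Bigl(\sum_{r^2<4Nn}P_\nu(r,n)\,c(r^2-4Nn,r)\Bigr)q^n$$
is a modular form of weight $k+1+\nu$ for $\SL_2(\Z)$.
\end{prop}

\begin{proof}
Write formally $\Phi=\sum_{\nu\geq0}g_\nu\cdot(2\pi iz)^\nu$, where
$$g_\nu:=\frac1{\nu!}\sum_{n\geq1}\Bigl(\sum_{r^2<4Nn}r^\nu c(r^2-4Nn,r)\Bigr)q^n\in\C[[q]].$$
Expanding \eqref{gegenbauer} gives
\begin{equation}\label{triangular}
(k-1)!\,\xi_\nu=\sum_{0\leq l\leq\nu/2}\frac{(-N)^l\,(k+\nu-l-1)!}{l!}\Bigl(q\frac{d}{dq}\Bigr)^{l}g_{\nu-2l}.
\end{equation}
We use the following result from \S3 of \cite{EZ85}. If the $g_\nu$ are holomorphic on $|q|<1$, then the identity of formal power series in $z$
\begin{equation}\label{law}
\Phi\Bigl(\frac{a\tau+b}{e\tau+d},\frac{z}{e\tau+d}\Bigr)=(e\tau+d)^{k+1}\exp\Bigl(\frac{2\pi iNez^2}{e\tau+d}\Bigr)\Phi(\tau,z)
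\end{equation}
holds for all $\left(\begin{smallmatrix}a&b\\ e&d\end{smallmatrix}\right)\in\SL_2(\Z)$ if and only if the right hand side of \eqref{triangular} is a modular form of weight $k+1+\nu$ for every $\nu$. This gives the ``only if'' part.

Conversely, assume that all the $\xi_\nu$ are modular forms. The system \eqref{triangular} is triangular with non-zero diagonal. So each $g_\nu$ is a linear combination of derivatives of $\xi_0,\dots,\xi_\nu$, and it converges for $|q|<1$. Hence \eqref{law} holds formally.

It remains to show that $\Phi$ converges. Put $t:=q^{1/4N}$. For $\mu\in\Z/2N\Z$ and $\nu\geq0$, put
$$h_\mu:=\sum_{D}c(D,\mu)\,t^{-D}\in\C[[t]],\qquad
\theta_\mu:=\sum_{r\equiv\mu}t^{r^2}\zeta^r,\qquad
\theta_{\mu,\nu}:=\frac1{\nu!}\sum_{r\equiv\mu}r^\nu t^{r^2}.$$
Then $\Phi=\sum_\mu h_\mu\theta_\mu$ and
\begin{equation}\label{system}
g_\nu=\sum_{\mu}h_\mu\,\theta_{\mu,\nu}\qquad\text{in }\C[[t]].
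\end{equation}
For a set $B$ of $2N$ indices $\nu$, let $d_B:=\det(\theta_{\mu,\nu})_{\mu,\ \nu\in B}$. It is holomorphic on $|t|<1$. By \eqref{system} and Cramer's rule, the formal series $d_Bh_\mu$ converges on $|t|<1$, for all $B$ and $\mu$.

Fix $t_0$ with $0<|t_0|<1$. The $2N$ entire functions $z\mapsto\theta_\mu(t_0,z)$ involve disjoint sets of powers of $\zeta$, so they are linearly independent. Hence the matrix $(\theta_{\mu,\nu}(t_0))_{\mu,\nu}$ has rank $2N$, and $d_B(t_0)\neq0$ for some $B$.

It follows that $h_\mu$ is the Taylor series at $0$ of the meromorphic function $(d_Bh_\mu)/d_B$ on $|t|<1$, for any $B$ with $d_B\neq0$. This function does not depend on $B$, so it has no pole at any $t_0$. Hence $h_\mu$ converges on $|t|<1$.

Thus $\Phi=\sum_\mu h_\mu\theta_\mu$ is holomorphic in $(\tau,z)$, and it satisfies \eqref{law}. It satisfies the elliptic transformation law of index $N$ because each $\theta_\mu$ does. Its Fourier expansion is supported on $r^2<4Nn$. Therefore $\Phi\in\Jac$.
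\end{proof}

\begin{thebibliography}{GKZ87}

\bibitem[ABS22]{ABS22} C. Alfes, J. H. Bruinier, M. Schwagenscheidt, \emph{Harmonic weak Maass forms and periods II}, preprint (2022).

\bibitem[BS15]{BS15} B. Bhatt, P. Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque 369 (2015).

\bibitem[Bo99]{Bo99} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem[BEY21]{BEY21} J. H. Bruinier, S. Ehlen, T. Yang, \emph{CM values of higher automorphic Green functions for orthogonal groups}, Invent. Math. 225 (2021).

\bibitem[DRS12]{DRS12} H. Darmon, V. Rotger, I. Sols, \emph{Iterated integrals, diagonal cycles and rational points on elliptic curves}, Publ. Math. Besan\c{c}on (2012).

\bibitem[De71]{De71} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp.\ 355, Lecture Notes in Math. 179 (1971).

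\bibitem[EZ85]{EZ85} M. Eichler, D. Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser (1985).

\bibitem[GKZ87]{GKZ87} B. Gross, W. Kohnen, D. Zagier, \emph{Heegner points and derivatives of $L$-series. II}, Math. Ann. 278 (1987).

\bibitem[Ho10]{Ho10} K. Hopkins, \emph{Higher-weight Heegner points}, Experiment. Math. 19 (2010).

\bibitem[Ja88]{Ja88} U. Jannsen, \emph{Continuous \'etale cohomology}, Math. Ann. 280 (1988).

\bibitem[Ku21]{Ku21} S. Kudla, \emph{Remarks on generating series for special cycles on orthogonal Shimura varieties}, Algebra Number Theory 15 (2021).

\bibitem[LN19]{LN19} M. Longo, M.-H. Nicole, \emph{The $p$-adic variation of the Gross--Kohnen--Zagier theorem}, Forum Math. 31 (2019).

\bibitem[Ne92]{Ne92} J. Nekov\'a\v{r}, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. 107 (1992).

\bibitem[Ne95]{Ne95} J. Nekov\'a\v{r}, \emph{On the $p$-adic height of Heegner cycles}, Math. Ann. 302 (1995).

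\bibitem[Qi21]{Qi21} C. Qiu, \emph{Modularity and heights of CM cycles on Kuga--Sato varieties}, preprint (2021).

\bibitem[Sa90]{Sa90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sc90]{Sc90} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem[SZ88]{SZ88} N.-P. Skoruppa, D. Zagier, \emph{Jacobi forms and a certain space of modular forms}, Invent. Math. 94 (1988).

\bibitem[Xu10]{Xu10} H. Xue, \emph{Gross--Kohnen--Zagier theorem for higher weight forms}, Math. Res. Lett. 17 (2010).

\bibitem[YZZ09]{YZZ09} X. Yuan, S.-W. Zhang, W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).

\bibitem[Za85]{Za85} D. Zagier, \emph{Modular points, modular curves, modular surfaces and modular forms}, Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111 (1985).

\bibitem[Ze15]{Ze15} S. Zemel, \emph{A Gross--Kohnen--Zagier type theorem for higher-codimensional Heegner cycles}, Res. Number Theory 1 (2015).

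\bibitem[Zh97]{Zh97} S.-W. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).

\end{thebibliography}

\end{document}
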